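# The Turnstile Space Complexity of Every Function of One Variable: Estimation and Perfect Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alon, Matias and Szegedy asked for which functions $g$ the sum $\sum_i g(x_i)$ can be estimated in small space in a data stream. Braverman, Chestnut, Woodruff and Yang answered this for turnstile streams, except for a class they called nearly periodic. We remove the exception. For every $g:\mathbb Z\to[0,\infty)$ with $g(0)=0$, we prove nearly matching space bounds for multi-pass estimation, one-pass estimation and one-pass perfect sampling.

For even $g$, two-pass estimation takes polylogarithmic space exactly when $\sqrt g$ is subadditive up to polylogarithmic factors. If $g$ is also polynomially bounded above and below, one-pass perfect sampling takes polylogarithmic space exactly when $|g(v+y)+g(v-y)-2g(v)|\le \mathrm{polylog}\cdot g(y)$. The algorithms build on the Poisson limit of coordinate duplication, which Swartworth, Woodruff and Zhou used for $L_p$ sampling.

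## 1. Introduction

Fix $g:\mathbb Z\to[0,\infty)$ with $g(0)=0$. Let $n,M\ge2$, $N=nM$ and $L=\log_2N$. A stream of at most $N^3$ updates $x_i\gets x_i\pm1$ defines an integer vector whose final value $x$ lies in $[-M,M]^n$. Any larger fixed power of $N$ would also do. Put $G=G(x)=\sum_i g(x_i)$.

- An **$\varepsilon$-estimator** outputs $(1\pm\varepsilon)G$ with probability at least $2/3$.
- A **perfect sampler**, when $G>0$, reports failure with probability at most $1/3$. Conditioned on not failing, it outputs $i$ with probability $g(x_i)/G\pm n^{-c}$, for a prescribed constant $c\ge5$.

Space is the number $S\ge1$ of bits kept between updates. Our upper bounds count random seeds. Our lower bounds allow a free public random string and unbounded computation. The notation $\tilde O$ hides powers of $L$, and no hidden constant in Theorem 1 depends on $g$.

### 1.1 Previous results

**Estimation.** The question for general $g$ was posed in [AMS]. Braverman and Ostrovsky [BO] characterized the tractable increasing functions, and Braverman and Chestnut [BC] treated decreasing ones. Braverman, Chestnut, Woodruff and Yang [BCWY] proved one-pass and two-pass zero–one laws for even functions that are not *nearly periodic*. Roughly, a nearly periodic function drops by polynomial factors at infinitely many points $y$ and almost repeats under a shift by each such $y$.

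Pettie and Wang [PW] showed that characteristic exponents of Lévy processes are tractable. This covers many nearly periodic functions but is not a characterization. To my knowledge, the nearly periodic case has remained open.

**Perfect sampling.** Turnstile samplers are known for particular functions:

- $L_0$ [JST];
- $|v|^p$ for $p\le2$ [JW], with fast updates for $p<2$ [SWZ] and $p=2$ [WZ];
- $|v|^p$ for $p>2$, certain polynomials, $\log(1+|v|)$ and capped powers [WXZ].

The general samplers of [PW] require insertion-only streams. I know of no earlier characterization for turnstile streams.

### 1.2 Results

For $T>0$ and $y\in\mathbb Z$, define the *chain norm*

$$\|y\|_T=\min\Big\{\sum_{t=1}^k\sqrt{g(y_t)+T/n}\ :\ k\ge0,\ \ y=\sum_{t=1}^k\pm y_t,\ \ y_t\in\mathbb Z,\ |y_t|\le M\Big\}.$$

Three properties follow directly from the definition.

- **(N1)** $\|\cdot\|_T$ is even and subadditive, and $\|0\|_T=0$.
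- **(N2)** $\|y\|_T^2\ge T/n$ for $y\ne0$, and $\sum_i\|x_i\|_T^2\le G+T$.
- **(N3)** $\|y\|_T$ is nondecreasing in $T$, while $\|y\|_T/\sqrt T$ is nonincreasing.

Write $\Delta_yg(v)=g(v+y)+g(v-y)-2g(v)$. In each line below, the arguments of $g$ range over $[-M,M]$, and $T$ is the largest value of $g$ at those arguments. Cases with $T=0$ are omitted.

$$g(v)\le K\|v\|_T^2, \tag{1}$$

$$g(v)\le K\|u-v\|_T^2\quad\text{whenever } g(u)\le(1-\varepsilon)g(v), \tag{2}$$

$$\big(\sqrt{g(u)}-\sqrt{g(v)}\big)^2\le K\|u-v\|_T^2, \tag{3}$$

$$|\Delta_yg(v)|\le K\|y\|_T^2. \tag{4}$$

Let $\kappa_0$ be the least $K\ge1$ for which (1) always holds. Define $\kappa_1(\varepsilon)$ in the same way from (2), and $\kappa_2$ from (3) and (4) together. These parameters depend on $g,n,M$, and are at most $2n$ by (N2).

**Theorem 1.** *For every $g$ and every $0<\varepsilon\le1/4$, the following space bounds hold.*

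| Task | Lower bound | Upper bound |
|---|---|---|
| (a) $\varepsilon$-estimation in $q\ge2$ passes | $\Omega(\kappa_0/q)$ | $\tilde O(\kappa_0/\varepsilon^2)$, in two passes |
| (b) $\varepsilon$-estimation in one pass | $\Omega(\varepsilon\,\kappa_1(4\varepsilon))$ | $\tilde O(\kappa_1(\varepsilon/16)/\varepsilon^2)$ |
| (c) perfect sampling in one pass | $\Omega(\kappa_2(n,M))$ | $\tilde O(\kappa_2(n,N^2))$ |

*The algorithms fail with probability at most $N^{-c}$. Their worst-case update time is $\mathrm{poly}(L/\varepsilon)$ for estimation and $\mathrm{poly}(L)$ for sampling. In (b) and (c) they are linear sketches that depend on $g$ only through an upper bound on the relevant $\kappa$.*

For a constant number of passes, the bounds match up to $\mathrm{poly}(L/\varepsilon)$ factors, with a constant-factor change of accuracy in (b) and a polynomial change of range in (c). None of these losses affects the following zero–one laws.

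Call estimation *tractable* if it takes space $\mathrm{poly}(L/\varepsilon)$ for all $n,M,\varepsilon$. Call sampling tractable if it takes space $\mathrm{poly}(L)$. Consider these conditions, each required for all $M\ge2$ and $0<\varepsilon<1$:

- **(A)** $\sqrt{g(y_1+\dots+y_k)}\le\mathrm{polylog}(M)\sum_t\sqrt{g(y_t)}$ whenever $\sum_t|y_t|\le M$.
- **(B)** $|g(v+y)-g(v)|\le\varepsilon g(v)+\mathrm{poly}(\varepsilon^{-1}\log M)\,g(y)$ whenever $|v|,|y|\le M$.
- **(C)** $|\Delta_yg(v)|\le\mathrm{polylog}(M)\,g(y)$ whenever $|v|,|y|\le M$.

**Theorem 2.** *Let $g$ be even.*

1. *Two-pass estimation is tractable if and only if (A) holds. Polylogarithmically many passes do not enlarge this class.*
2. *One-pass estimation is tractable if and only if (A) and (B) hold.*
3. *Suppose $(2|v|)^{-C}\le g(v)\le(2|v|)^C$ for some $C$ and all $v\neq0$. Then one-pass perfect sampling is tractable if and only if (C) holds.*

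Parts 1 and 2 also hold, with the same proof, for the subpolynomial notion of tractability in [BCWY]. There one takes $\varepsilon=M^{-o(1)}$ and replaces the factors in (A) and (B) by $M^{o(1)}$. Examples appear in Section 8.

### 1.3 Ideas and credit

Jayaram and Woodruff [JW] duplicate each coordinate many times, so that the sketching error barely depends on which coordinate is sampled. Swartworth, Woodruff and Zhou [SWZ] pass to infinitely many duplicates and simulate the limiting Poisson process directly.

We put the points of that process below a threshold into a CountSketch [CCF], without rescaling their values. The error seen by a copy then has *exactly* the same law for every coordinate. We can draw from this law by querying a copy that was never inserted. This lets us cancel the bias of a nonlinear $g$ by a telescoping sum of second differences.

The telescoping is in the spirit of unbiased and antithetic multilevel Monte Carlo [RG, GS]. Geometric sampling rates come from [IW]. The lower bounds extend the Hellinger-distance method of [BJKS]. The chain norm is a weighted relative of the ShortLinearCombination problem of [BCWY].

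## 2. Poisson CountSketch

"With high probability" (w.h.p.) means with probability $1-N^{-c'}$, where the constant $c'$ can be made as large as needed. Errors of size $N^{-c'}$ are called *negligible*. The letter $C$ denotes sufficiently large constants, not always the same.

We assume that $N$ is large and $\varepsilon\ge n^{-1/2}$, since otherwise we can store $x$. We use full randomness until Section 5.

Let $Y$ be a linear combination of independent Poisson variables with coefficients in $[0,1]$, and let $\mathbb EY\le m$. Bernstein's inequality gives

$$\Pr[|Y-\mathbb EY|>t]\le2e^{-t^2/(2m+t)}. \tag{5}$$

A **table** of rate $\lambda\le N^{O(1)}$ and width $B$ has $r=\Theta(L)$ rows of $B$ counters. Each coordinate independently receives $\mathrm{Poisson}(\lambda)$ **copies**. This is the limit as $k\to\infty$ of making $k$ duplicates, giving each a standard exponential variable, and keeping those below $\lambda/k$.

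Each copy has an independent uniform **mark** $\mu=(b_a,\sigma_a)_{a\le r}\in([B]\times\{\pm1\})^r$. A copy of $i$ contributes $\sigma_ax_i$ to counter $\mathsf C[a,b_a]$ in each row $a$. The **reading** of a mark is

$$R(\mu)=(\sigma_a\mathsf C[a,b_a])_{a\le r}.$$

The **phantom reading** $\mathbf Z$ is the reading of a fresh uniform mark that was never inserted. Flipping that mark's signs shows that $\mathbf Z$ and $-\mathbf Z$ have the same law.

The next lemma is a case of the Mecke formula for Poisson processes.

**Lemma 3.** *For every $i$ and every $\psi:\mathbb Z^r\to[0,\infty)$,*

$$\mathbb E\sum_{\text{copies }\mu\text{ of }i}\psi(R(\mu))=\lambda\,\mathbb E\,\psi(x_i\mathbf 1+\mathbf Z).$$

*Proof.* Given that $i$ has $k$ copies, the reading of any one of them has the law of $x_i\mathbf 1+\mathbf Z$ given that $i$ has $k-1$ copies. The Poisson probabilities satisfy $kp_k=\lambda p_{k-1}$. Sum over $k$. ∎

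Next we show that random signs give square-root cancellation in every norm on $\mathbb Z$, up to a logarithm. This is what handles nearly periodic functions.

**Lemma 4.** *Let $\|\cdot\|$ satisfy (N1). Let $y_1,\dots,y_k$ be integers with $\sum_t|y_t|+1\le H$, and put $s^2=\sum_t\|y_t\|^2$. For independent uniform signs $\sigma_t$, with probability at least $0.9$,*

$$\Big\|\sum_t\sigma_ty_t\Big\|\le2s\sqrt{\ln(20H)}.$$

*Proof.* Assume $s>0$. Let $U^\pm=\sum_{t:\sigma_t=\pm1}y_t$. These two variables have the same law, supported on at most $H$ values. So some $v$ has $\Pr[U^+=v]\ge1/H$.

Changing $\sigma_t$ changes $f=\|U^+-v\|$ by at most $\|y_t\|$. By McDiarmid's inequality, each tail of $f-\mathbb Ef$ at distance $u$ has probability at most $e^{-2u^2/s^2}$. Since $\Pr[f=0]\ge1/H$, the lower tail gives $\mathbb Ef\le s\sqrt{(\ln H)/2}$. The upper tail then gives, with probability at least $0.95$,

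$$f\le s\sqrt{(\ln H)/2}+s\sqrt{(\ln20)/2}\le s\sqrt{\ln(20H)}.$$

The same holds for $\|U^--v\|$. Apply the triangle inequality to $U^+-U^-$. ∎

Say that $R\in\mathbb Z^r$ is **$\rho$-close** to $v$ if $\|R_a-v\|\le\rho$ for more than half of the rows $a$.

**Lemma 5.** *Fix a norm satisfying (N1) and $\rho>0$. Suppose*

$$B\ge CL\Big(1+\lambda\sum_i\|x_i\|^2/\rho^2\Big).$$

*Then w.h.p. $\mathbf Z$ is $\rho$-close to $0$, and the reading of every copy of every $i$ is $\rho$-close to $x_i$.*

*Proof.* W.h.p. $1+\sum_{\text{copies}}|x_i|\le H$ for a fixed $H=N^{O(1)}$. Put $V=\rho^2/(4\ln(20H))$, and give each copy of $i$ the load $\min(1,\|x_i\|^2/V)$. The expected total load is at most $B/20$. By (5), the total load is at most $B/10$ w.h.p.

Fix copy counts satisfying both bounds. The entries of $\mathbf Z$ are now independent. In each row, the load in the phantom's bucket has mean at most $0.1$, so it is less than $1$ with probability at least $0.9$. In that case the squared norms in the bucket sum to less than $V$. Lemma 4 then bounds the entry's norm by $\rho$ with probability at least $0.9$.

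Each entry is therefore good with probability at least $0.8$, and Hoeffding's inequality proves the first claim. By Lemma 3, the expected number of copies violating the second claim is $n\lambda$ times the failure probability of the first. ∎

## 3. Estimation

Put $\zeta=\varepsilon/16$. Take $K\ge\kappa_0$ for two passes, or $K\ge\kappa_1(\zeta)$ for one pass. Let

$$J=\lceil\log_2(n/\zeta)\rceil,\qquad\Lambda=CL/\zeta^2.$$

Keep tables $j=0,\dots,J$ with rates $\lambda_j=\Lambda2^{-j}$ and width $B=\Theta(L\Lambda K)$. They use $\tilde O(K/\varepsilon^2)$ bits.

### Guessing the scale

A *guess* is a positive number $\Gamma=2^tg(v)$ with $|v|\le M$ and integer $0\le t\le\lceil\log_2n\rceil$. There are $O(ML)$ guesses. If $G>0$, one of them lies in $[G,2G)$.

It suffices to compute numbers $\hat G_\Gamma$ such that, w.h.p.,

$$|\hat G_\Gamma-G|\le4\zeta\Gamma\quad\text{for every guess }\Gamma\ge G. \tag{6}$$

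Indeed, scan the guesses in decreasing order and return the first $\hat G_\Gamma\ge\Gamma/3$, or $0$ if there is none. Note that $4\zeta\le1/16$. If $G=0$, the output is $0$. Otherwise the scan stops no later than the guess in $[G,2G)$. Where it stops we have $G\ge\Gamma/4$, so the error is at most $16\zeta G=\varepsilon G$.

By a union bound, we may now fix one guess $\Gamma\ge G$.

### An ideal estimator

Put $T_j=2^{-j}\Gamma$ and $\ell_j(s)=\min(s,2T_j)-\min(s,T_j)$. This function is nondecreasing, takes values in $[0,T_j]$, and vanishes for $s\le T_j$. For $0\le s\le2\Gamma$ we have $\sum_j\ell_j(s)=(s-T_J)_+$. Define

$$Y_t=\sum_{j=0}^J\lambda_j^{-1}\sum_{\text{copies in table }j}\ell_j(t\,g(x_i)),$$

where $i$ is the coordinate of the copy.

For $t\in\{1-\zeta,\,1/(1-\zeta)\}$, the mean $\sum_i(t\,g(x_i)-T_J)_+$ is within $3\zeta\Gamma$ of $G$. Each copy contributes at most $\Gamma/\Lambda$, so (5) gives $|Y_t-\mathbb EY_t|\le\zeta\Gamma$ w.h.p. Hence any number between $Y_{1-\zeta}$ and $Y_{1/(1-\zeta)}$ satisfies (6).

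In table $j$, use the norm $\|\cdot\|_{T_j}$ and the radius $\rho_j=\frac14\sqrt{T_j/K}$. By (N2),

$$\lambda_j\sum_i\|x_i\|_{T_j}^2/\rho_j^2\le32\Lambda K. \tag{7}$$

Lemma 5 applies, so we may assume that every copy's reading is $\rho_j$-close to its value.

### One pass

For each copy in table $j$, find some $u\in[-M,M]$ to which its reading is $\rho_j$-close. Two majorities intersect, so $\|u-x_i\|_{T_j}\le2\rho_j$. Let $T=\max(g(u),g(x_i))$.

If $T\le T_j$, then $\ell_j(g(u))=\ell_j(g(x_i))=0$. Otherwise (N3) gives $\|u-x_i\|_T^2\le T/(4K)$. By (2), both values of $g$ then exceed $(1-\zeta)T$. In either case,

$$\ell_j((1-\zeta)g(x_i))\le\ell_j(g(u))\le\ell_j(g(x_i)/(1-\zeta)).$$

So substituting $g(u)$ for $g(x_i)$ in $Y_1$ gives a valid $\hat G_\Gamma$.

### Two passes

Call a copy *$T$-loud* if more than half of the entries of its reading satisfy $\|R_a\|_T>\frac12\sqrt{T/K}$. By (N3), the sets of $T$-loud copies in a table are nested as $T$ varies. In each table, keep the largest such set of size at most $B$, if there is one. This rule does not depend on $\Gamma$. The second pass computes $x_i$ exactly for all kept copies.

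A $T_j$-loud copy in table $j$ has $\|x_i\|_{T_j}>\rho_j$. By (7) and (5), w.h.p. there are at most $B$ copies with this property. So every $T_j$-loud copy is kept.

If $g(x_i)\ge T_j$, then (1) and (N3) give $\|x_i\|_{T_j}\ge\sqrt{T_j/K}=4\rho_j$. Every copy of $i$ in table $j$ is then $T_j$-loud. Thus we know all nonzero terms of $Y_1$ and can take $\hat G_\Gamma=Y_1$.

## 4. Perfect sampling

Let $K\ge\kappa_2(n,N^2)$. In this section, chains may use steps of size up to $N^2$.

Inequality (3) implies $\kappa_1(\varepsilon)\le4\kappa_2/\varepsilon^2$. An independent one-pass estimator, run with range $N^2$, therefore uses $\tilde O(K)$ bits and w.h.p. supplies a number $\Gamma\in[4G,8G]$. Condition on such a $\Gamma$. It is needed only for decoding.

We describe one **trial**. Keep independent tables $j=0,\dots,J$, where $J=\lceil CL\rceil$. Table $j$ has rate $2^{-j}$, width $\Theta(LK)$, and its own phantom reading $\mathbf Z_j$. Put

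$$\|\cdot\|=\|\cdot\|_\Gamma,\qquad T_j=2^{-j}\Gamma,\qquad\delta=1/500,\qquad\rho_j=\tfrac\delta3\sqrt{T_j/K}.$$

By (N2), $2^{-j}\sum_i\|x_i\|^2/\rho_j^2=O(K)$, so Lemma 5 applies.

### The noise

Let $\mathrm{ctr}_j(R)$ be the first entry of $R$ to which $R$ is $2\rho_j$-close, or $R_1$ if there is none. Then

$$\mathrm{ctr}_j(v\mathbf 1+R)=v+\mathrm{ctr}_j(R),\qquad\mathrm{ctr}_j(-R)=-\mathrm{ctr}_j(R).$$

If $R$ is $\rho_j$-close to $v$, a qualifying entry exists and $\|\mathrm{ctr}_j(R)-v\|\le3\rho_j$.

The variables $Z_j=\mathrm{ctr}_j(\mathbf Z_j)$ are independent, symmetric, and known to the decoder. Call an integer $z$ **$j$-small** if

$$\|z\|\le\delta\sqrt{T_j/K}\quad\text{and}\quad|z|\le N^{3/2}.$$

Let $\mathcal E$ be the event that $Z_j$ is $j$-small for every $j$. It holds w.h.p., by Lemma 5 and because each table has $O(n+L)$ copies w.h.p. By Lemma 3, w.h.p. the error $\mathrm{ctr}_j(R)-x_i$ of every copy in every table $j$ is also $j$-small.

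### The weights

Define a soft threshold by

$$\phi(s)=\begin{cases}0&0\le s\le1,\\(s-1)^2/2&1\le s\le2,\\s-3/2&s\ge2,\end{cases}\qquad f_j(v)=T_j\,\phi(g(v)/T_j).$$

For $j\ge1$, let

$$w_j(v,z)=\frac1{T_j}\Big(f_j(v)-\frac{f_{j-1}(v+z)+f_{j-1}(v-z)}2\Big),$$

and let $\bar w_j$ be $w_j$ clipped to $[0,2]$. A copy in table $j\ge1$ with reading $R$ receives the weight

$$\bar w_j\big(\mathrm{ctr}_j(R)+Z_{j+1}+\dots+Z_J,\ Z_{j-1}\big).$$

Let $A_i$ be the total weight of the copies of $i$, and put $A_{\max}=CL$. If $\sum_iA_i\le A_{\max}$, the trial outputs each $i$ with probability $A_i/A_{\max}$. In all remaining cases it fails.

The next lemma shows that clipping changes nothing when the noise is small.

**Lemma 6.** *Fix $i$, and let $z_j$ be $j$-small for each $j$.*

1. *Every point $u=x_i+\sum_j\tau_jz_j$ with $\tau_j\in\{-1,0,1\}$ satisfies $|u|\le N^2$ and $g(u)\le\Gamma$. Consequently (3) and (4) hold at these points with the norm $\|\cdot\|_\Gamma$.*
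2. *For $j\ge1$, the number $w=w_j(x_i+z_j+\dots+z_J,\,z_{j-1})$ lies in $[0,2]$. It is zero if $g(x_i)\le T_j/2$.*

*Proof.* For part 1, we have $|u|\le M+(J+1)N^{3/2}\le N^2$. Summing a geometric series gives $\sqrt K\|u-x_i\|\le4\delta\sqrt\Gamma$. Suppose $T=g(u)>\Gamma$. Since $g(x_i)\le\Gamma/4$, (3) and (N3) give

$$\tfrac12\sqrt T\le\sqrt{g(u)}-\sqrt{g(x_i)}\le\sqrt K\|u-x_i\|_T\le4\delta\sqrt T,$$

a contradiction. The consequence follows from (N3).

For part 2, write

$$v=x_i+z_j+\dots+z_J,\quad s_0=\frac{g(v)}{T_j},\quad s_\pm=\frac{g(v\pm z_{j-1})}{T_j},\quad a=\sqrt{\frac{g(x_i)}{T_j}}.$$

Since $\sum_{k\ge j-1}\sqrt{T_k}\le5\sqrt{T_j}$, part 1 shows that $\sqrt{s_0},\sqrt{s_+},\sqrt{s_-}$ are all within $5\delta=0.01$ of $a$. It also gives $|s_++s_--2s_0|\le2\delta^2$.

Let $\Phi(s)=2\phi(s/2)$, so that $w=\phi(s_0)-\frac12(\Phi(s_+)+\Phi(s_-))$. The function $\Phi$ vanishes on $[0,2]$ and is affine on $[4,\infty)$. Its derivative lies in $[0,1]$ and is $\frac12$-Lipschitz.

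If $a\le1.4$, then $s_0,s_\pm<2$, so $w=\phi(s_0)\in[0,\frac12]$. If moreover $a^2\le1/2$, then $s_0<1$ and $w=0$.

If $a>1.4$, write $w=(\phi-\Phi)(s_0)-E$, where $E=\frac12(\Phi(s_+)+\Phi(s_-))-\Phi(s_0)$. The function $\phi-\Phi$ is nondecreasing. It equals $1/8$ at $3/2$ and equals $3/2$ on $[4,\infty)$. Since $s_0>3/2$, the first term of $w$ lies in $[1/8,3/2]$. It remains to bound $E$.

- If $a\ge3$, all three arguments lie where $\Phi$ is affine, so $|E|\le\delta^2$.
- If $a<3$, then $|s_\pm-s_0|\le0.13$. Taylor's theorem gives $|E|\le\delta^2+0.13^2/4<0.01$.

In both cases $w\in[0,2]$. ∎

**Lemma 7.** *Up to a negligible additive error, $\mathbb EA_i=g(x_i)/\Gamma$.*

*Proof.* Put $W_j=Z_j+\dots+Z_J$. Apply Lemma 3 to table $j$, conditionally on the other tables and their phantoms. Since $\mathrm{ctr}_j$ commutes with translation,

$$\mathbb EA_i=\sum_{j=1}^J2^{-j}\,\mathbb E\,\bar w_j(x_i+W_j,Z_{j-1}).$$

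Conditioning the right side on $\mathcal E$ changes it negligibly, because $\bar w_j$ is bounded. On $\mathcal E$, Lemma 6 lets us replace $\bar w_j$ by $w_j$.

Given $\mathcal E$, the $Z_j$ are still independent and symmetric. Thus both $W_j+Z_{j-1}$ and $W_j-Z_{j-1}$ have the conditional law of $W_{j-1}$. With $F_j=\mathbb E[f_j(x_i+W_j)\mid\mathcal E]$, the sum becomes

$$\sum_{j=1}^J\frac{2^{-j}}{T_j}(F_j-F_{j-1})=\frac{F_J-F_0}\Gamma.$$

Part 1 of Lemma 6 gives $F_0=0$. Also $|f_J-g|\le\frac32T_J$ everywhere, and by symmetry

$$\big|\mathbb E[g(x_i+Z_J)\mid\mathcal E]-g(x_i)\big|=\tfrac12\big|\mathbb E[\Delta_{Z_J}g(x_i)\mid\mathcal E]\big|\le\delta^2T_J.$$

Hence $|F_J-g(x_i)|/\Gamma\le2^{1-J}$, which is negligible. ∎

### From weights to a sample

By Lemma 6, w.h.p. a copy of $i$ in table $j$ has positive weight only if $T_j<2g(x_i)$. The number of such copies is Poisson with mean at most

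$$\sum_i\ \sum_{j:\,T_j<2g(x_i)}T_j/\Gamma\le4G/\Gamma\le1.$$

So $\sum_iA_i\le A_{\max}$ w.h.p. Each $A_i$ is at most twice a Poisson variable of mean at most $1$, so $\mathbb EA_i^2\le8$. By Cauchy–Schwarz, the event that the total weight exceeds $A_{\max}$ contributes negligibly to $\mathbb EA_i$.

A trial therefore outputs $i$ with probability $g(x_i)/(\Gamma A_{\max})$, up to negligible error. In particular, it succeeds with probability $\Omega(1/L)$. Run $\Theta(L^2)$ independent trials and return the first success. The result is $i$ with probability $g(x_i)/G\pm N^{-c}$, and failure has probability at most $N^{-c}$. The total space is $\tilde O(K)$.

## 5. Seeds, update time and decoding

Take $\varepsilon=1$ in this section when discussing the sampler. Round widths up to powers of two, and truncate and round the Poisson laws at negligible cost in total variation. The copies and marks of coordinate $i$ are then determined by a block $\omega_i$ of $b=\tilde O(\varepsilon^{-2})$ random bits. Phantom marks are stored explicitly.

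We generate the blocks with Nisan's generator [Nis], following Indyk [Ind]. For any $w$, it uses a seed of $O((w+b+\log n)\log n)$ bits and computes any block in time polynomial in the seed length. It fools, with error $2^{-w}$, every program that reads the blocks once in order and keeps $w$ bits between blocks. Each trial and each estimator gets its own seed.

Sections 3 and 4 rely only on two kinds of quantities, combined by union bounds and Cauchy–Schwarz.

1. **Tail probabilities of copy counts and of the sums $Y_t$.** A program can accumulate each sum in $O(L)$ bits, after rounding the terms of $Y_t$ to multiples of $N^{-C}\Gamma$.
2. **For a fixed $i$, expectations of functions of $\omega_i$, the readings of the copies of $i$, and the phantom readings.** These functions are bounded by $N^{O(1)}$. They include $A_i$, $A_i^2$ and the indicators of all closeness and smallness events. Fix the phantom marks and a value of $\omega_i$. A program checks that block $i$ has this value and accumulates the $\tilde O(\varepsilon^{-2})$ relevant counters. Summing over the values of $\omega_i$ multiplies the error by $2^b$.

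A suitable $w=\tilde O(\varepsilon^{-2})$ preserves all these quantities up to negligible error. An update generates one block per seed and changes $\tilde O(\varepsilon^{-2})$ counters, whatever the value of $K$. A second-pass update is a lookup in a sorted list. This proves the upper bounds in Theorem 1.

**Decoding space.** Suppose $g$ is given by an oracle whose values have polylogarithmically many bits. Then decoding also fits in the stated space. Round each step cost in the chain norm up to a multiple of $\sqrt{T/n}$. This changes the norm by at most a factor of two and keeps $\|y\|_T/\sqrt T$ nonincreasing, so it affects only constants.

Every norm comparison has threshold at most $\sqrt T$. It is therefore a reachability question on $N^{O(1)}$ pairs (position, cost used), which Savitch's algorithm solves in polylogarithmic space. The rest of decoding loops over copies, guesses and candidate values. For loud sets, it suffices to try $T=2^{-j}\Gamma$ with $\Gamma$ a guess. We make no claim of fast decoding time.

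## 6. Lower bounds

Let $\mathrm h^2(P,Q)=1-\int\sqrt{PQ}=\frac12\|\sqrt P-\sqrt Q\|_2^2$. We use these standard facts from [BJKS].

- The Hellinger distance $\mathrm h$ is a metric, and $\|P-Q\|_1\le2\sqrt2\,\mathrm h(P,Q)$.
- If a uniform bit selects a sample from $P$ or $Q$, the mutual information between the bit and the sample is at least $\mathrm h^2(P,Q)$.
- In a private-coin protocol, the probability of a transcript is a product of nonnegative factors, each depending on only one player's input.

All three lower bounds follow from one lemma. Its second-order estimate gives the bound for sampling.

**Lemma 8.** *Fix a $q$-pass algorithm with $S$ bits, $T>0$ and $\theta\in(0,1]$. Let $y\ne0$ satisfy $d:=\|y\|_T/\sqrt T\le1$, and put $\eta=d\sqrt{qS/\theta}$.*

*There are a random index $I\in[n-1]$ and a random integer vector $X\in[-M,M]^n$ with $X_I=X_n=0$ and $\mathbb E\,G(X)\le\theta T$. For each $a,b\in\{0,1\}$, there is a random stream of length at most $4(n-1)\sqrt nM$ with net vector $X+(a+b)y\,\mathbf e_I$. The laws $Q_{ab}$ of ($I$, public string, final state) on these streams satisfy*

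$$\|Q_{ab}-Q_{a'b'}\|_1=O(\eta),\qquad\|Q_{11}-Q_{10}-Q_{01}+Q_{00}\|_1=O(\eta^2).$$

*Proof.* Take an optimal chain $y=\sum_{t=1}^k\sigma_ty_t$, with partial sums $s_0=0,\dots,s_k=y$. Put $c_t=\sqrt{g(y_t)/T+1/n}$. Then $\sum_tc_t=d$, so $k\le\sqrt n$.

**The protocol.** There are four players. For each coordinate $i<n$, each player holds one entry of a tuple $\xi_i=(\alpha,\beta,\alpha',\beta')\in\{0,\dots,k\}^4$. They add $s_\alpha$, $-s_\beta$, $s_{\alpha'}$ and $-s_{\beta'}$, respectively, to $x_i$. They run the algorithm in turn and announce its state after each turn. The transcript $\Pi$ has at most $4qS$ bits.

**The inputs.** Form a path from $(0,0,0,0)$ to $(k,k,0,0)$. In the first two entries it goes from $(t-1,t-1)$ to $(t,t)$, through $(t,t-1)$ if $\sigma_t=1$ and through $(t-1,t)$ otherwise. The intermediate tuple has net value $y_t$, and the diagonal tuples have net value $0$. Give both edges the cost $c_t$. Form the analogous path to $(0,0,k,k)$ in the last two entries.

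Each of the $4k$ edges changes one player's entry, and their costs $c_e$ sum to $4d$. Put $\pi_e=\theta/(4ndc_e)$. Since $1/c_e\le nc_e$,

$$\sum_e\pi_e\le\theta,\qquad n\sum_e\pi_ec_e^2=\theta,\qquad\sum_e1/\pi_e=16nd^2/\theta. \tag{8}$$

Independently for each $i<n$, set $D_i=e$ with probability $\pi_e$, and let $\xi_i$ be a uniform endpoint of $e$. With the remaining probability, set $D_i=\emptyset$ and $\xi_i=(0,0,0,0)$. Choose $I$ uniformly and independently. Let $X$ be the net vector with coordinate $I$ set to zero. By (8), $\mathbb E\,G(X)\le\theta T$.

**Information.** Let $U$ be the public string. The $\xi_i$ are independent given $(D,U)$, so the conditional mutual informations satisfy

$$\sum_{i<n}\mathrm I(\xi_i;\Pi\mid D,U)\le4qS.$$

Let $P_z$ be the law of $(I,D_{-I},U,\Pi)$ when $\xi_I$ is overwritten by $z$. For an edge $e=\{z,z'\}$, let $\mathrm h_e=\mathrm h(P_z,P_{z'})$. Conditioning on $D_i=e$ and averaging over $i$ gives $\sum_e\pi_e\mathrm h_e^2\le4qS/(n-1)$. Cauchy–Schwarz and (8) give $\sum_e\mathrm h_e=O(\eta)$. Hence $P_{kk00}$ and $P_{00kk}$ are within Hellinger distance $O(\eta)$ of $P_{0000}$.

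**Product structure.** Given $(I,D_{-I},U)$, the four players' inputs are independent, because each edge changes only one entry. So the density of $P_z$ is a product of four factors, one for each entry of $z$.

Write $P_{uv00}=\mathsf a_u\mathsf b_v$. Integrating the inequality

$$\sqrt{\mathsf a_0\mathsf a_k}\,(\mathsf b_0+\mathsf b_k)\ge2\sqrt{\mathsf a_0\mathsf b_0\mathsf a_k\mathsf b_k}$$

gives $\mathrm h^2(P_{0000},P_{k000})\le2\,\mathrm h^2(P_{0000},P_{kk00})=O(\eta^2)$. The same argument applies to $P_{00k0}$.

Define the stream for $(a,b)$ by setting $\xi_I=(ak,0,bk,0)$. Write the corresponding density as $\tilde Q_{ab}=\mathsf A_a\mathsf B_b$. We have shown that $\tilde Q_{10}$ and $\tilde Q_{01}$ are $O(\eta)$-close to $\tilde Q_{00}$. The product form gives $\mathrm h(\tilde Q_{00},\tilde Q_{11})=\mathrm h(\tilde Q_{10},\tilde Q_{01})$. So all pairwise Hellinger distances are $O(\eta)$.

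Finally, $\tilde Q_{11}-\tilde Q_{10}-\tilde Q_{01}+\tilde Q_{00}=(\mathsf A_1-\mathsf A_0)(\mathsf B_1-\mathsf B_0)$ equals

$$\Big[(\sqrt{\mathsf A_1}-\sqrt{\mathsf A_0})(\sqrt{\mathsf B_1}+\sqrt{\mathsf B_0})\Big]\cdot\Big[(\sqrt{\mathsf A_1}+\sqrt{\mathsf A_0})(\sqrt{\mathsf B_1}-\sqrt{\mathsf B_0})\Big].$$

Each bracket is a sum of two differences of the form $\sqrt{\tilde Q_{ab}}-\sqrt{\tilde Q_{a'b'}}$, so it has $L_2$ norm $O(\eta)$. By Cauchy–Schwarz, the product has $L_1$ norm $O(\eta^2)$. Passing to the marginals $Q_{ab}$ does not increase $L_1$ norms. ∎

We now apply the lemma. Inequalities (1)–(4) hold with $K=2$ whenever the norm on the right exceeds $\sqrt T$. They are trivial or vacuous when its argument is zero. So we may assume the lemma's hypotheses.

**Proof of the lower bound in (a).** Take $y=v$, $T=g(v)$ and $\theta=1/100$. On stream $00$, we have $G\le T/4$ with probability at least $0.96$. On stream $10$, we have $G\ge T$. The estimator distinguishes them with constant advantage, so $\eta=\Omega(1)$. This is (1) with $K=O(qS)$. ∎

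**Proof of the lower bound in (b).** Suppose $g(u)\le(1-4\varepsilon)T$, where $T=g(v)$. Take $y=v-u$ and $\theta=\varepsilon/25$. Append updates adding $u$ to coordinate $I$.

On stream $00$, we have $G\le(1-3\varepsilon)T$ with probability at least $0.96$. On stream $10$, we have $G\ge T$. Since $(1+\varepsilon)(1-3\varepsilon)<1-\varepsilon$, again $\eta=\Omega(1)$. Hence $\kappa_1(4\varepsilon)=O(S/\varepsilon)$. ∎

**Proof of the lower bound in (c).** Consider (4). Let $v^*\in\{v-y,v,v+y\}$ satisfy $g(v^*)=T$, and take $\theta=1$. Then $\eta^2\ge1/n$ by (N2). We show that $|\Delta_yg(v)|=O(\eta^2T)$, for which we may assume $\eta\le1$.

Append updates adding $v-y$ to coordinate $I$ and $v^*$ to coordinate $n$. On stream $ab$, put

$$t_{ab}=\frac{g(v+(a+b-1)y)}T,\qquad\alpha_{ab}=\Pr[\text{output }I],\qquad\beta_{ab}=\Pr[\text{output }n].$$

The appended updates depend only on $I$. So $\alpha_{ab}$ and $\beta_{ab}$ are integrals of fixed $[0,1]$-valued functions against $Q_{ab}$. By Lemma 8, their pairwise differences are $O(\eta)$ and their mixed second differences are $O(\eta^2)$.

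Apply the sampler's guarantee to each fixed stream and average. This gives

$$\alpha_{ab}=t_{ab}\beta_{ab}\pm2n^{-c},$$

however the failure probability depends on the stream. Since $\mathbb EG\le3T$, Jensen's inequality gives $\beta_{ab}\ge\frac29-n^{-c}\ge\frac19$.

The map $(\alpha,\beta)\mapsto\alpha/\beta$ has bounded first and second derivatives on $[0,1]\times[\frac19,1]$. Taylor expansion at $(\alpha_{00},\beta_{00})$ therefore yields

$$|t_{11}-t_{10}-t_{01}+t_{00}|=O(\eta^2+n^{-c})=O(\eta^2).$$

This is (4) with $K=O(S)$.

For (3), take $y=v-u$ and choose $v^*\in\{u,v\}$ with $g(v^*)=T$. Append $u$ to coordinate $I$ and $v^*$ to coordinate $n$. The same comparison, using only streams $00$ and $10$, gives $|g(u)-g(v)|=O(\eta T)$. Therefore

$$\big(\sqrt{g(u)}-\sqrt{g(v)}\big)^2\le(g(u)-g(v))^2/T=O(S)\,\|u-v\|_T^2.$$

This completes the proof of Theorem 1. ∎

## 7. Proof of the zero–one laws

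By Theorem 1, each task is tractable exactly when its parameter is $\mathrm{poly}(L)$, or $\mathrm{poly}(L/\varepsilon)$ in the case of $\kappa_1$. To bound a parameter, we need only consider $\|y\|_T\le\sqrt T$. An optimal chain then has at most $\sqrt n$ steps, of total length at most $N$. Since $g$ is even, (A) implies

$$g(y)\le\mathrm{polylog}(N)\,\|y\|_T^2\quad\text{whenever }\|y\|_T\le\sqrt T. \tag{9}$$

**Part 1.** If (A) holds, (9) bounds $\kappa_0$.

Conversely, suppose $\kappa_0$ is polylogarithmic. Choose $n=O(M^3)$ with $M\sqrt{\kappa_0/n}\le1/2$. Let $v=\sum_ty_t$ with $\sum_t|y_t|\le M$, and let $T=g(v)>0$. There are at most $M$ nonzero steps, so (1) gives

$$\sqrt T\le\sqrt{\kappa_0}\sum_t\sqrt{g(y_t)}+\tfrac12\sqrt T.$$

This is (A).

**Part 2.** Suppose (A) and (B) hold, and $g(u)\le(1-\varepsilon)g(v)$. Applying (B) with $\varepsilon/2$ gives $g(v)\le\mathrm{poly}(L/\varepsilon)\,g(u-v)$. Now (9) bounds $\kappa_1(\varepsilon)$.

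Conversely, one-pass tractability implies (A) by part 1. For (B), work with range $2M$ and choose $n=\mathrm{poly}(M/\varepsilon)$ with $n\ge2\kappa_1(\varepsilon/2)$. Suppose $|g(v+y)-g(v)|>\varepsilon g(v)$. The smaller of the two values is then at most $1-\varepsilon/2$ times the larger one, $T$. By (2),

$$T\le\kappa_1(\varepsilon/2)\,(g(y)+T/n).$$

Hence $|g(v+y)-g(v)|\le T\le2\kappa_1(\varepsilon/2)\,g(y)$, which proves (B).

**Part 3.** Suppose $\kappa_2$ is polylogarithmic. Apply (4) with range $2M$ and with $n=M^{O(1)}$ so large that $T/n\le g(y)$ for all relevant $T$ and $y\ne0$. This gives (C).

Conversely, assume (C). Let $|v|,|y|\le M$ with $g(v)>g(v+y)$, and put $m=\lceil\sqrt{g(v)/g(y)}\rceil=M^{O(1)}$. Sum second differences along $v,v+y,\dots,v+my$. For some $P=\mathrm{polylog}(M)$, this gives

$$0\le g(v+my)\le g(v)-m\big(g(v)-g(v+y)\big)+\binom m2Pg(y).$$

Thus $g(v)-g(v+y)\le(1+P/2)\sqrt{g(v)g(y)}$. Divide by $\sqrt{g(v)}$, and treat the opposite case by exchanging the endpoints. We obtain

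$$\big|\sqrt{g(v+y)}-\sqrt{g(v)}\big|\le\mathrm{polylog}(M)\sqrt{g(y)}. \tag{10}$$

Telescoping (10) proves (A), and hence (9). Combining (9) with (10) and (C) proves (3) and (4) with polylogarithmic $K$. ∎

## 8. Examples

If $g$ is even and $\sqrt g$ is subadditive, then $\|y\|_T^2\ge g(y)$. So (3) holds with $K=1$, and $\kappa_1(\varepsilon)\le4/\varepsilon^2$.

**Lévy exponents and subadditive functions.** Suppose $g$ is even and subadditive, or $g(v)=av^2+\int(1-\cos tv)\,\nu(dt)$ with $a\ge0$ and $\nu$ a positive measure. In both cases $\sqrt g$ is subadditive and $|\Delta_yg(v)|\le2g(y)$, so $\kappa_2\le2$. One sketch with polylogarithmic space and update time therefore gives a perfect sampler for each of these functions. They include $\min(|v|,\tau)$ for every cap $\tau$, and the nearly periodic example $2^{-\mathrm{ord}_2(v)}$ of [BCWY].

**Large moments.** Let $g(v)=|v|^p$ with $p>2$. Since $|y|^p+T/n\ge y^2(T/n)^{1-2/p}$, we have $\|y\|_T^2\ge y^2(T/n)^{1-2/p}$. The left sides of (3) and (4) are $O_p(T^{1-2/p}y^2)$, with $y=u-v$ in (3). We recover the $\tilde O(n^{1-2/p})$ space bound of [WXZ] for perfect sampling, with worst-case polylogarithmic update time.

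**Perfect sampling can be polynomially harder than estimation.** Let $g(v)=\min(v^2,\tau^2)$ for an integer $1\le\tau\le M/2$. Since $\sqrt g$ is subadditive, estimation takes space $\mathrm{poly}(L/\varepsilon)$. One-pass perfect sampling takes space

$$\tilde\Theta(\min(\tau,\sqrt n)).$$

For the lower bound, take $v=\tau$ and $y=\lceil\tau/\sqrt n\rceil$. Then $|\Delta_yg(v)|\ge\tau y$ and $\|y\|_T^2\le2y^2$. For the upper bound, if $T<\tau^2$ then $\Delta_yg(v)=2g(y)$. If $T=\tau^2$, then $|\Delta_yg(v)|\le4\tau\|y\|_T$, and $\|y\|_T\ge\max(1,\tau/\sqrt n)$ for $y\ne0$.
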